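\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\stmt}[2]{\bigskip\noindent{\bf #1.} {\em #2}\par}
\newcommand{\pf}{\bigskip\noindent{\bf {\em Proof.}} }

\begin{document}

\title[The Macaev Norm and Supramenability]{The Macaev Norm, Exponential Growth and Supramenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Voiculescu's invariant $k_\infty^-$ of the left regular representation of a finitely generated group equals the growth entropy of the group. In particular, quasicentral approximate units relative to the Macaev norm exist exactly when the growth is subexponential. We also construct a finitely generated supramenable group of exponential growth. This answers a question of Rosenblatt, and it shows that the vanishing of $k_\infty^-$ is strictly stronger than supramenability.
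\end{abstract}

\maketitle

\section{Introduction}

The invariant $k_\infty^-$ is the obstruction to quasicentral approximate units relative to the Macaev norm. In \cite{V16} Voiculescu proved that a finitely generated group is supramenable if $k_\infty^-$ vanishes on its left regular representation. He asked whether the converse holds, and whether either property amounts to subexponential growth (\cite[Remark 3.1]{V16}, \cite[Section 9]{V18}). In this paper we answer these questions. The invariant equals the growth entropy, and there is a supramenable group on which it is positive.

Positivity of $k_\infty^-$ was known for groups carrying a finitary random walk of positive entropy \cite{V93} and for non-supramenable groups \cite{V16}. Okayasu (\cite{O04}, \cite{O06}) related the invariant to the entropy of subshifts. He bounded it above by the growth entropy and obtained equality for certain groups, among them the hyperbolic groups which split over a finite group. We follow him in using a subshift. Ours consists of the lexicographically first geodesics, which Lyons \cite{L} used, together with a theorem of Furstenberg \cite{F}, in studying random walks.

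A group is supramenable if each non-empty subset has measure $1$ for some invariant finitely additive measure with values in $[0,\infty]$. Rosenblatt \cite{R} showed that subexponential growth implies supramenability. His question about the converse is recorded as open in \cite{BE17} and \cite{dlH}. By a theorem of Kellerhals--Monod--R\o rdam \cite{KMR}, a counterexample is a group of exponential growth containing no Lipschitz copy of the binary tree. Our construction uses Grigorchuk's recursion \cite{G}, and it controls growth by counting the points which visit a given place, as in the work of Bartholdi--Erschler on inverted orbits \cite{BE12}. The intermediate groups combine small growth with hyperbolic behavior; for related examples see Sauer--Schesler \cite{SS}.

In Section~\ref{s2} we compute $k_\infty^-$. In Section~\ref{s3} we reduce the construction of the group to an inductive step. Section~\ref{s4} contains two lemmas, and in Section~\ref{s5} we carry out the step.

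\section{The value of $k_\infty^-$}\label{s2}

Let $G$ be a group with a finite symmetric generating set $K$ and word length $|\ |_K$, and let $\lambda$ be its left regular representation. The growth entropy is
\[
v(G,K)=\lim_{n\to\infty}n^{-1}\log\#\{g\mid |g|_K\le n\}.
\]
The Macaev norm of a compact operator with singular values $s_1\ge s_2\ge\dots$ is $\sum s_k/k$. It is denoted by $|\ |_\infty^-$, and functions on $G$ are regarded as diagonal operators. The number $k_\infty^-(\lambda(K))$ is the least value of $\lim_m\max_{s\in K}|[A_m,\lambda(s)]|_\infty^-$ over sequences of finite rank operators $0\le A_m\uparrow I$ (see \cite{V18}).

\stmt{Theorem 2.1}{For every $G$ and $K$ we have $k_\infty^-(\lambda(K))=v(G,K)$.}

\pf Put $v=v(G,K)$. The upper bound is known, and we recall the argument. If $A_m$ is multiplication by $(1-|g|_K/m)_+$, then $[A_m,\lambda(s)]$ has norm at most $1/m$ and rank at most $e^{vm+o(m)}$. So its Macaev norm is at most $v+o(1)$.

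For the lower bound assume $v>0$ and order $K$. The {\em normal word} of $g$ is the lexicographically first among the shortest words $x_1\dots x_n$ with $g=x_n\cdots x_1$. Subwords of normal words are normal. Hence the sequences with all initial segments normal form a subshift $\mathcal S\subset K^{\mathbb N}$. Let $a_n$ count the normal words of length $n$, and let $a'_n$ count those which extend to a point of $\mathcal S$. Given $n$, there is $n'$ such that a normal word of length $n$ which can be prolonged by $n'$ letters extends to a point of $\mathcal S$. Then $a_{kn+n'}\le (a_n')^k|K|^{n'}$ for all $k$, so $a_n'\ge e^{vn}$. Thus $\mathcal S$ has topological entropy $v$, and it carries an ergodic measure $\mu$ of entropy $v$.

Put $p_s=\mu(x_1=s)$ and $g_n(x)=x_n\cdots x_1$. Fix $0<\delta<\min(v,1)$ and let $h=v-\delta$. The theorems of Shannon--McMillan--Breiman, Birkhoff and Egorov give $n_0$ and a set $E$ with $\mu(E)>1-\delta$ such that
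\[
\mu([x_1\dots x_n])\le e^{-hn},\qquad \#\{i\le n\mid x_i=s\}\le(p_s+\delta)n
\]
for $x\in E$, $n\ge n_0$ and $s\in K$. Let $n_1\ge n_0$. For $|g|_K=n\ge n_1$ define
\[
F_s(g)=\mu\{x\in E\mid g_n(x)=g,\ x_{n+1}=s\}\le e^{-hn},
\]
and put $F_s(g)=0$ for shorter $g$.

Let $U\subset G$ have $k$ elements. Treating separately the elements of length less than $\lceil h^{-1}\log k\rceil$ and the others, we get
\[
\sum_{g\in U}F_s(g)\le (p_s+\delta)h^{-1}\log k+n_0+3 .
\]
With $c_s=(p_s+\delta)h^{-1}+\delta$, this is at most $c_s\log k$ for $k\ge k_0$, where $k_0$ does not depend on $n_1$. Choose $n_1$ so that $k_0e^{-hn_1}\le\delta$. Then the sum is at most $c_s(1+\frac12+\dots+\frac1k)$ for every $k$. Summation by parts gives
\[
\sum_g F_s(g)|\varphi(g)|\le c_s|\varphi|_\infty^-
\]
for every $\varphi$ vanishing at infinity.

Now let $0\le A_m\uparrow I$ have finite rank, and let $f_m\in\ell^1(G)$ be the diagonal of $A_m$. The function $f_m(s\,\cdot)-f_m$ is the diagonal of $\lambda(s)^*[A_m,\lambda(s)]$, and passing to the diagonal does not increase the Macaev norm. Telescoping along the paths $(g_n(x))_{n\ge n_1}$ we obtain
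\[
\begin{aligned}
\int_E f_m(g_{n_1}(x))\,d\mu&\le\sum_{s,g}F_s(g)|f_m(sg)-f_m(g)|\\
&\le\Big(\sum_s c_s\Big)\max_s|[A_m,\lambda(s)]|_\infty^- .
\end{aligned}
\]
The left side tends to $\mu(E)>1-\delta$ as $m\to\infty$. Since $\sum c_s\to1/v$ as $\delta\to0$, the theorem follows.\qed

\stmt{Corollary 2.1}{The following conditions on a finitely generated group $G$ are equivalent:
\begin{itemize}
\item[(i)] $k_\infty^-(\lambda(K))=0$;
\item[(ii)] $G$ has subexponential growth;
\item[(iii)] $G$ has Monod's fixed-point property for cones.
\end{itemize}}

\pf Theorem 2.1 gives (i)$\Leftrightarrow$(ii). By \cite[Theorems 7 and 8]{M}, (ii) implies (iii), and (iii) means that for every non-zero bounded $f\ge0$ there is an invariant positive linear form $\mathcal I$, on the functions dominated by finite sums of translates of $f$, with $\mathcal I(f)=1$.

Suppose $v>0$. In the notation above, put
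\[
f(g)=e^{hn}\mu\{x\in E\mid g_n(x)=g\},\qquad n=|g|_K .
\]
This function is bounded and non-zero. Let $f_s$ be its restriction to the elements whose normal word ends with $s$. Then $\sum f_s\le f$ and $\sum f_s(s\,\cdot)=e^hf$. So $e^h\mathcal I(f)\le\mathcal I(f)$, and (iii) fails.\qed

\bigskip
In particular (i) is preserved by direct products, which was asked in \cite[Section 9]{V18}, and the group sought in \cite[Problem 43]{M} does not exist.

\section{A supramenable group of exponential growth}\label{s3}

\stmt{Theorem 3.1}{There is a finitely generated supramenable group of exponential growth.}

\stmt{Corollary 3.1}{There is a finitely generated supramenable group with $k_\infty^-(\lambda(K))>0$ and without the fixed-point property for cones.}

\bigskip
In a group with a word length, an {\em $L$-tree of depth $n$} is an injective map $\phi$, defined on the binary words of length at most $n$, such that $\phi(x)^{-1}\phi(x0)$ and $\phi(x)^{-1}\phi(x1)$ have length at most $L$. By \cite[Theorem 1.1]{KMR}, a non-supramenable group receives an injective Lipschitz map from ${\mathbb F}_2$. If it is finitely generated, it therefore contains $L$-trees of all depths for some $L$. We shall exclude one value of $L$ at a time by passing to quotients within the following class of groups. From now on all actions on finite sets and on $\Z$ are on the right.

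Let $A$ be a finite group and $Z$ a finite set with at least $10$ elements. Let $D$ be the free product of $A$ and eleven groups of order $2$, generated by
\[
s,\ t,\ \alpha,\ \beta,\ \gamma,\ h,\ h^{(1)},\ h^{(2)},\ h^{(3)},\ r,\ r'.
\]
Take a copy $D_i=\{x_i\mid x\in D\}$ for each $i\in Z$, and an involution $e_{ii'}$ for each two-element subset $\{i,i'\}\subset Z$. The {\em letters} are the non-trivial elements of the finite free factors of $D_i$, with {\em support} $\{i\}$, and the $e_{ii'}$, with support $\{i,i'\}$. Let $W$ be the free product of all these groups, modulo the relations that letters with disjoint supports commute. It is a graph product of finite groups, hence residually finite \cite{Gr}. Put
\[
\Gamma=\Gamma(A,Z)=W\rtimes\Sym(Z),\qquad G=G(A,Z)=[\Gamma,\Gamma],
\]
where $q^{-1}x_iq=x_{iq}$ and similarly for $e_{ii'}$. We write $|\ |$ for the word length in $\Gamma$ with respect to the letters and the permutations.

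Modulo the normal closure of $\Alt(Z)$, any two generators of $\Gamma$ can be replaced by generators with disjoint supports, so the quotient is finite abelian. Thus $G$ is this normal closure. It is perfect and of finite index in $\Gamma$, hence finitely generated and undistorted.

Put $B=A*\langle s\rangle$ and $\Delta=(\prod_{i\in Z}B_i)\rtimes\Sym(Z)\subset\Gamma$. For a finite symmetric generating set $K$ of $G$ define
\[
v^*(K)=\liminf_{n\to\infty}n^{-1}\log\#\{g\in G\cap\Delta\mid |g|_K\le n\}\le v(G,K).
\]

\stmt{Proposition 3.1}{Let $0<v<v^*(K)$ and $L\in\mathbb N$. There are a finite group $A'$, a finite set $X$ with $|X|\ge10$, and a homomorphism $\Psi$ of $G$ onto $G'=G(A',X)$ with the following properties: $v^*(\Psi(K))>v$, and for some $n$ the group $G'$ contains no $L$-tree of depth $n$ with respect to $\Psi(K)$.}

\bigskip\noindent{\bf {\em Proof of Theorem 3.1.}} Start with $G_0=G(\Z/3,\{1,\dots,10\})$ and any $K$. Since $[B_1,B_1]\subset G_0\cap\Delta$ contains a non-abelian free group, we can fix $0<v<v^*(K)$. Applying the proposition with $L=1,2,\dots$ gives surjections $G_0\to G_1\to\cdots$. Let $G_\infty$ be the direct limit, and use the images of $K$ as generators throughout.

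By submultiplicativity, the ball of radius $n$ in each $G_L$ has at least $e^{vn}$ elements. For large $L$ it maps bijectively onto the ball in $G_\infty$. So $G_\infty$ has exponential growth. An $L$-tree in $G_\infty$ lifts, edge by edge, to an $L$-tree in $G_L$. Hence for no $L$ does $G_\infty$ contain $L$-trees of all depths, and $G_\infty$ is supramenable.\qed

\bigskip
The idea behind Proposition 3.1 is as follows. Elements of $G'$ move the points of $X$ and write letters on them. Exponential growth comes from bringing new points to a fixed place and writing on them there. We arrange that a sufficient supply of new points requires frequent use of a certain long word $u$. A well chosen path can spend a small fraction of its length on $u$. A random path in an $L$-tree branches at every step, and for this reason it seldom traverses $u$ quickly.

\section{Two lemmas}\label{s4}

Let $Z=\{1,\dots,m\}$. For $i\ge2$ write $e_i=e_{1i}$. Let $W_0\subset W$ be generated by the letters whose supports avoid $1$, and $W_i$ by those whose supports avoid $1$ and $i$. For an odd integer $\ell\ge3$ put
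\[
V=D_1\times W_0,\qquad w=e_2e_3\cdots e_m,\qquad u=w^\ell,\qquad\Lambda=\langle V,u\rangle .
\]
Let $\epsilon:W\to\{\pm1\}$ be the character which is $-1$ on $t_1$ and $e_2$, and $1$ on all other letters. Thus $\epsilon(u)=-1$.

Given a subgroup $\Lambda'\supset\Lambda$ of finite index in $W$, let $\Sigma$ be the set of all functions $\sigma:W/\Lambda'\to\{\pm1\}$. Put $\theta_\sigma(g)=\epsilon(g)\sigma(g\Lambda')$, so that
\begin{equation}\label{theta}
\theta_\sigma(gg')=\epsilon(g')\theta_\sigma(g)\qquad(g\in W,\ g'\in\Lambda).
\end{equation}
Define $\chi_\sigma:W\to\Z$ by
\[
\chi_\sigma(1)=0,\qquad\chi_\sigma(gt_1)=\chi_\sigma(g)+\theta_\sigma(g),\qquad\chi_\sigma(gx)=\chi_\sigma(g)
\]
for all letters $x\ne t_1$. By \eqref{theta} this is compatible with the relations of $W$. Extend $\theta_\sigma$ and $\chi_\sigma$ to $\Gamma$ by making them right $\Sym(Z)$-invariant. The symbol $\E$ denotes a uniform average.

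Along the powers of $t_1u$ the function $\chi_\sigma$ changes by $1$ in every $\ell(m-1)+1$ steps. The first lemma says that along a tree it changes much more slowly.

\stmt{Lemma 4.1}{Given $L$ and $\kappa>0$, there are $\ell$, $R$ and $\Lambda'$ such that every $L$-tree $\phi$ of depth $R$ in $\Gamma$ satisfies
\[
\E_{x\in\{0,1\}^R}\ \E_{\sigma\in\Sigma}\,|\chi_\sigma(\phi(x))-\chi_\sigma(\phi(\emptyset))|\le\kappa R/\ell .
\]}

\pf {\em Step 1: a tree on which $W$ acts.} The group $W$ is obtained from $V$ by amalgamating each $W_i\times\langle e_i\rangle$ along $W_i$. Erasing the vertices of valence $2$ which correspond to these groups in the Bass--Serre tree, we get a tree with vertex set $W/V$ and base point $o=V$. Its edges are the translates of the edges $[o,e_io]$, which we say have type $i$. The pointwise stabilizer of $[o,e_io]$ is $W_i$. The letters of a power of $w$ trace a geodesic, since consecutive types differ. The pointwise stabilizer of $[o,w^{\pm1}o]$ is $\bigcap_{i\ge2} W_i$. This group is trivial, because the composition of the natural retractions onto the $W_i$ kills every letter.

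A {\em run} is a translate of $[o,w^{\ell-1}o]$, with either orientation. Let $\nu(g)$ be the largest number of edge-disjoint runs in $[o,go]$.

The segments $[o,uo]$ and $d[o,u^{-1}o]$, where $d\in V$, begin with edges of different types. If $d\ne1$, then $[o,u^{\pm1}o]$ and $d[o,u^{\pm1}o]$, with equal signs, share fewer than $m-1$ edges. So in the path traced by a reduced word in $V$ and $u^{\pm1}$, fewer than $m-1$ edges cancel on each side of each junction. Consequently $\Lambda=V*\langle u\rangle$, and
\begin{equation}\label{run}
[o,go]\text{ begins with a run for every }g\in\Lambda\setminus V.
\end{equation}

{\em Step 2: $\Lambda$ is an intersection of subgroups of finite index.} This is an instance of the completion method of \cite{Hag}, and we give the argument. Take a cycle with base vertex $0$ whose edges spell $u$. Let $e_i$ exchange the ends of every edge labelled $e_i$, and let $V$ act trivially. This is an action of $W$. Mark an edge as far from $0$ as possible, and join each vertex $z$ to $0$ by the arc which avoids it.

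For a letter $x\in V$ put $c(z,x)=x$ if $x$ commutes with all labels on this arc, and $c(z,x)=1$ otherwise. Put $c(z,e_i)=1$, except that crossing the marked edge has value $u$ in the forward direction and $u^{-1}$ in the backward direction. Each $c(z,\cdot)$ is a homomorphism on $V$. If $x\in W_i$, then $c(\cdot,x)$ agrees at the two ends of an unmarked edge labelled $e_i$. At the ends of the marked edge $c(\cdot,x)=1$ for all $x\in V$, since the arcs contain all labels. Thus $c$ respects the relations and extends to a cocycle with values in $\Lambda$.

On the stabilizer of $0$ this cocycle is a retraction onto $\Lambda$. A retract of a residually finite group is closed in the profinite topology, and the assertion follows.

{\em Step 3: averaging over $\sigma$.} We claim that, given $\ell$ and $R$, there is $\Lambda'$ such that
\begin{equation}\label{signs}
\E_\sigma|\chi_\sigma(g'g)-\chi_\sigma(g')|\le\nu(g)+\sqrt{LR+1}
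\qquad(g,g'\in W,\ |g|\le LR).
\end{equation}
For each such $g$ fix an expression $g=d_0e_{i_1}d_1\cdots e_{i_k}d_k$ with $d_a\in V$, where $k\le LR$ is the distance from $o$ to $go$. Let $g_a$ be the prefix preceding $d_a$. By Step 2 we can choose $\Lambda'$ to exclude those of the finitely many elements $g_a^{-1}g_b$ which are not in $\Lambda$. We have
\[
\chi_\sigma(g'g)-\chi_\sigma(g')=\sum_{a:\ \epsilon(d_a)=-1}\epsilon(g'g_a)\,\sigma(g'g_a\Lambda').
\]
If $g_ao$ is an interior vertex of a run in $[o,go]$, then $d_a\in W_{i_a}W_{i_{a+1}}\subset W_0$, so $a$ does not occur in this sum. Consider the indices $a$ in the sum for which $g_a\Lambda=g_b\Lambda$ for some $b>a$. By \eqref{run} a run starts at each such $g_ao$, and by the preceding remark these runs are edge-disjoint. So there are at most $\nu(g)$ such indices. The other terms are independent random signs, and \eqref{signs} follows.

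{\em Step 4: averaging over $x$.} Let $f_k\in W$ be the $W$-component of $\phi(x_1\dots x_k)$. Then $|f_k^{-1}f_{k+1}|\le L$. Since $\phi$ is injective, for $k<k'$ and any $g$ we have
\begin{equation}\label{spread}
\operatorname{Prob}(f_k^{-1}f_{k'}=g)\le m!\,2^{k-k'} .
\end{equation}
We show that if $\ell$ is large, then $\E_x\,\nu(f_0^{-1}f_R)\le\kappa R/2\ell$ for all $R$ and $\phi$.

Fix an integer $Q>4/\kappa$. The projection of $f_ko$ to the geodesic $[f_0o,f_Ro]$ moves by at most $L$ at each step. Take a maximal-size family of edge-disjoint runs in this geodesic. Each run passes through vertices $f\tilde w^io$, $0\le i\le\ell-1$, in this order, where $f\in W$ and $\tilde w=w^{\pm1}$. Let $k_i$ be the first time at which the projection is at or beyond $f\tilde w^io$. At most $R/Q\ell\le\kappa R/4\ell$ of the runs have $k_{\ell-1}-k_0>Q\ell$.

For each other run, if $\ell$ is large, there are $1\le i\le\ell/3$ and $2\ell/3\le i'\le\ell-2$ with
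\[
k_{i+1}-k_i\le4Q,\qquad k_{i'+1}-k_{i'}\le4Q,\qquad k_{i'}-k_i\ge\ell/3L .
\]
The segment $f\tilde w^i[o,\tilde wo]$ lies on the geodesic from $f_{k_i-1}o$ to $f_{k_{i+1}}o$. Therefore $f_{k_i}^{-1}f\tilde w^i$ belongs to the set $F$ of elements which map $[o,wo]$ or $[o,w^{-1}o]$ into some $[go,g'o]$ with $|g|,|g'|\le4QL$. This set does not depend on $\ell$, and it is finite because the two segments have trivial pointwise stabilizers. The same applies to $i'$, so
\[
f_{k_i}^{-1}f_{k_{i'}}\in\bigcup_{|a|\le\ell}Fw^aF^{-1}.
\]
Different runs give different times $k_i$. By \eqref{spread}, the expected number of these runs is at most
\[
R\,m!\,(2\ell+1)|F|^2\,2^{1-\ell/3L},
\]
which is less than $\kappa R/4\ell$ for large $\ell$.

Fix such an $\ell$, then $R$ with $\sqrt{LR+1}\le\kappa R/2\ell$, and then $\Lambda'$ as in Step~3.\qed

\bigskip
For the second lemma let $\Phi=\langle a\rangle*\{1,b,c,d\}$ be the free product of a group of order $2$ and a Klein four-group. It acts on $\Z$ as follows: $a$ exchanges $2k$ and $2k+1$, both $b$ and $c$ exchange $2k-1$ and $2k$, and $d$ acts trivially. An element of $\Phi$ moves all even integers by one amount and all odd integers by the opposite amount.

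Define actions on $\{0,1\}^j\times\Z$ inductively by Grigorchuk's recursion. The element $a$ changes the first binary digit, and
\[
b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
\]
Here $b=(a,c)$ means that $b$ keeps the first digit and acts on the remaining coordinates as $a$ or as $c$, according as that digit is $0$ or $1$. Thus $f\in\Phi$ acts on the $\Z$-coordinate over $\mathbf y\in\{0,1\}^j$ through an element of $\Phi$, its section at $\mathbf y$. Let $\|f\|_{\mathbf y}$ be the distance by which this section moves the integers.

The sections of $aba,d,b,c$ at the digit $1$ are $a,b,c,d$. By induction, the action is transitive, and every element of $\Phi$ is the section at $1^j$ of an element fixing $1^j$. The action commutes with even translations of $\Z$. A generator has a section in $\{b,c,d\}$ only at $1^j$, so a point can pass from $2k-1$ to $2k$ only by arriving at $(1^j,2k)$.

For a word $f$ in $a,b,c,d$, let $\rho_{\mathbf y}(f)$ be the maximum of $\|f'\|_{\mathbf y}$ over the prefixes $f'$ of $f$. Put $\rho(f)=\sum_{\mathbf y}(\rho_{\mathbf y}(f)+1)$.

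\stmt{Lemma 4.2}{For each $j\ge1$ there are numbers $0<\eta\le2(7/8)^j$ and $b_j$ with the following properties.
\begin{itemize}
\item[(i)] Every word $f$ of length at most $n$ satisfies
\[
\rho(f)\le2\eta n+b_j\qquad\text{and}\qquad\rho(f)\le3(7/8)^jn+2\cdot8^j .
\]
\item[(ii)] For every even $J_1>0$ there are a word $f$, of some length $n\ge1$, and a finite set $Y^*$ of at least $\eta n/16$ points, each of which visits both $(1^j,0)$ and $(1^j,J_1)$ under prefixes of $f$.
\end{itemize}}

\pf We use weights as in \cite{Ba}. Give $a,b,c,d$ the weights $3,5,4,3$. Reduction of words does not increase the weight. The two sections of $b,c,d$ have total weights $7,6,5$, which are at most $7/8$ of the weights of $ab,ac,ad$. So the two sections of a reduced word of weight $S$ have total weight at most $\frac78(S+3)$. Iterating, we find that
\[
\mu(n):=\max_{\text{length}(f)\le n}\ \sum_{\mathbf y}\|f\|_{\mathbf y}\le2(7/8)^jn+2^j .
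\]
The sequence $\mu$ is subadditive. Let $\eta=\lim\mu(n)/n=\inf\mu(n)/n$. It is positive, because some element fixes $1^j$ and has section $ab$ there. Cutting $f$ into blocks of length $n_0$ gives
\[
\rho(f)\le n\,\mu(n_0)/n_0+2^j(n_0+1).
\]
Taking first $n_0$ large and then $n_0=4^j$ proves (i).

For (ii), take a word realizing $\mu(n_1)$ with $n_1$ large. Multiply it by a word of bounded length so that it acts trivially on $\{0,1\}^j\times\Z/2$. The result $f_0$ has length at most $2n_1$, and $\sum\|f_0\|_{\mathbf y}\ge\eta n_1/2$. Let $f=f_0^{J_1}$. Let $Y^*$ consist of the points $(\mathbf y,z)$ with $-J_1\|f_0\|_{\mathbf y}/2\le z<0$ which $f_0$ moves to the right. The numbers $\|f_0\|_{\mathbf y}$ are even, so $|Y^*|\ge J_1\eta n_1/8$, and $f$ carries these points to $z\ge J_1$.\qed

\section{The inductive step}\label{s5}

We now prove Proposition 3.1. The symbols $C$ and $C_1$ denote constants which depend only on $A,Z,K,L$ and $v$. Fix $L_1$ such that $|g|_K\le L$ implies $|g|\le L_1$. Let $\kappa>0$; its value will depend only on the same data. Apply Lemma 4.1 to $L_1$ and $\kappa$ to obtain $\ell,R,\Lambda'$, and fix a multiple $H$ of $m$ with $H\ge4L_1R$. The remaining parameters will be chosen in this order: a level $j$, a finite quotient $x\mapsto\bar x$ of $B$ which will be $A'$, a depth $n$, and even integers $0<J_1<J$.

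\bigskip\noindent{\bf The set $X$.} Put
\[
\Gamma_1=W\rtimes\Sym(Z\setminus\{1\}),\qquad
\hat W=\langle W_0,\,h_1,\,\Sym(Z\setminus\{1\})\rangle .
\]
Let $N$ be the largest normal subgroup of $\Gamma_1$ on whose cosets all the functions $\theta_\sigma|_{\Gamma_1}$ are constant. It has finite index. These functions are right $\hat W$-invariant by \eqref{theta}. So the maximality of $N$ implies that
\begin{equation}\label{core}
\text{the conjugates of the image of $\hat W$ in $\Gamma_1/N$ intersect trivially.}
\end{equation}
Let $\Omega=N\backslash\Gamma$, with $\Gamma$ acting on the right. The $\theta_\sigma$ are well defined on $\Omega$. For $i\in Z$ let $\Omega_i$ consist of the cosets $Ngq$ with $g\in W$ and $1q=i$. In particular $\Omega_1=\Gamma_1/N$ is a group. Put $M=|\Omega||\Sigma|$.

Let $O_0$ be a finite set consisting of the following distinct points: $o_B$ and $o_e$; two points $o_U,o_U'$ for each $\hat W$-orbit $U\subset\Omega_1$; two points $o_{\omega},o'_{\omega}$ for each $\omega\in\Omega_1$; and $|\Omega|+5$ further points, which we call {\em free}. Put
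\[
\begin{gathered}
\Xi=\Sigma\times\Z/4H\times\{1,\dots,13\},\qquad Y=\{0,1\}^j\times\Z/J,\\
y_0=(1^j,0),\qquad y_1=(1^j,J_1),\qquad O=O_0\sqcup(\Xi\times\{y_0\}),\\
X=\Omega\times\big(O_0\sqcup(\Xi\times Y)\big),\qquad X_0=\Omega\times O .
\end{gathered}
\]
A point outside $\Omega\times O_0$ is written $(\omega,\sigma,k,\iota,y)$, and $\iota$ is its {\em layer}. A point lies {\em over} $i$ if its first coordinate is in $\Omega_i$. The set $X_0$ does not depend on $j,A',J_1,J$.

\bigskip\noindent{\bf The homomorphism.} Let $\Gamma'=\Gamma(A',X)$. Let $\Psi_0:\Gamma\to\Sym(X)$ be the action on the first coordinate. We put $\Psi(q)=\Psi_0(q)$ for $q\in\Sym(Z)$, and $\Psi(x)=\tau(x)\Psi_0(x)$ for a letter $x$. The element $\tau(x)\in\Gamma'$ involves only points over the support of $x$. In the following list, all points lie over $1$ except in item 5.
\begin{itemize}
\item[1.] $\tau(t_1)$ adds $\theta_\sigma(\omega)$ to $k$.
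\item[2.] $\tau(\alpha_1)$ applies $a$ to $y$ if $k\in[0,H)$. The elements $\tau(\beta_1)$ and $\tau(\gamma_1)$ apply $b$ and $c$, respectively, to $y$ if $k\in[2H,3H)$.
\item[3.] The $\tau(h^{(1)}_1),\tau(h^{(2)}_1),\tau(h^{(3)}_1)$ act on the second factor of $\Omega_1\times O$ by three fixed involutions which generate $\Sym(O)$.
\item[4.] $\tau(h_1)$ exchanges $(\omega,o_U)$ with $(\omega,o'_U)$ whenever $\omega\in U$. It also exchanges $(\omega,o_{\omega'})$ with $(\omega'\omega,o'_{\omega'})$ for all $\omega,\omega'\in\Omega_1$.
\item[5.] $\tau(e_{12})$ maps $(\omega,o_e)$ to $(\omega\cdot(1\,2),o_e)$ for $\omega\in\Omega_1\cup\Omega_2$.
\item[6.] For a letter $x$ of $B$, $\tau(x_1)$ is the product of the elements $\bar x_\xi\in A'_\xi$ over all $\xi\in\Omega_1\times\{o_B\}$.
\item[7.] $\tau(r_1')$ is the product of the letters $s_\xi$ over all $\xi$ with $y=y_1$ and $\iota=1$.
\item[8.] Assign the ten named involutions other than $s$ to the layers $2,\dots,11$. Then $\tau(r_1)$ is the product of the assigned letters at all points of these layers with $y=y_1$, and of the letters $e_{\xi\xi'}$ for all pairs with $y=y_1$ which lie in layers $12$ and $13$ and agree in their other coordinates.
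\end{itemize}
Each $\tau(x)$ commutes with $\Psi_0(q)$ if $q$ preserves the support of $x$. So we can define $\tau$ on the remaining letters by conjugating with $\Psi_0(\Sym(Z))$. Each $\tau(x)$ also commutes with $\Psi_0(x')$ if the letters $x,x'$ have disjoint supports; for item 1 this is \eqref{theta}. In that case $\tau(x)$ and $\tau(x')$ commute as well, since they involve disjoint sets of points. Finally, $\Psi_0(t_1)$ inverts $\tau(t_1)$. On every other finite factor, $\tau$ is a homomorphism whose image commutes with the image under $\Psi_0$. Thus $\Psi:\Gamma\to\Gamma'$ is a homomorphism.

Write an element of $\Gamma'$ as a product of letters followed by a permutation. We say that it {\em writes} those letters on the points of their supports and then moves the points. In a product of several elements, each letter is thereby attached to the initial positions of the points on which it was written.

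\stmt{Lemma 5.1}{We have $\Psi(G)=G'$. There is $C_0$, independent of $j,A',J_1,J$, such that every element of $\Alt(X_0)$ equals $\Psi(g)$ for some $g\in G$ with $|g|_K\le C_0$.}

\pf Call a permutation of $X_0$ {\em available} if there is one $g\in\Gamma$ which $\Psi$ maps to it for all choices of $j,A',J_1,J$. These permutations form a group. For $E\subset\Omega_1$, let $\Alt(O)_E$ denote $\Alt(O)$ acting on the second factor of $E\times O$. Let $\mathcal E$ be the family of sets $E$ for which this group is available.

The kernel of $\Psi_0$ on $\langle h_1^{(1)},h_1^{(2)},h_1^{(3)}\rangle$ has index at most $|\Omega|!<|O|!$. It therefore acts on $O$ as a non-trivial normal subgroup of $\Sym(O)$, and so $\Omega_1\in\mathcal E$. By simplicity, $E\in\mathcal E$ as soon as one non-trivial element of $\Alt(O)_E$ is available. This has three consequences.
\begin{itemize}
\item[(a)] $\mathcal E$ is closed under intersections, as we see by taking commutators.
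\item[(b)] $\mathcal E$ is closed under right translation by $\Gamma_1$. Indeed, for a generator $x$ of $\Gamma_1$, conjugation by $\Psi(x)$ takes a $3$-cycle of free points in $\Alt(O)_E$ to a non-trivial element of $\Alt(O)_{Ex}$.
\item[(c)] Every $\hat W$-orbit $U$ is in $\mathcal E$. Indeed, let $o,o'$ be free. The commutator of $\Psi(h_1)$ with $(o_U\ o\ o')\in\Alt(O)_{\Omega_1}$ is a non-trivial element of $\Alt(O)_U$.
\end{itemize}
By \eqref{core}, $\mathcal E$ contains all singletons. Conjugating by $\Psi(\Sym(Z))$, we find that $\Alt(\{\omega\}\times O)$ is available for every $\omega\in\Omega$.

Now conjugate the $3$-cycles $(o_{\omega'}\ o\ o')$ in a single fiber by $\Psi(h_1)$, and the $3$-cycles $(o_e\ o\ o')$ in a single fiber by the $\Psi(e_{ii'})$. This gives available $3$-cycles linking any two fibers over $1$, and linking fibers over any two points of $Z$. A family of $3$-cycles whose supports form a connected hypergraph generates the alternating group on their union. So $\Alt(X_0)$ is available. Since it is perfect, its elements have preimages in $G$, and this gives $C_0$.

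Next consider the subgroup generated by $\Sym(Z)$, $t_1,\alpha_1,\beta_1,\gamma_1$ and the $e_i$. Its image lies in $\Sym(X)$ and preserves $\Omega\times O_0$. It can move any other point into $X_0$, as follows. First move $\omega$ into the image of $W$ in $\Omega_1$. By \eqref{theta}, powers of
\[
p=t_1u
\]
then change $k$ at will. So $\alpha_1,\beta_1,\gamma_1$ allow us to apply any element of $\Phi$ to $y$, and $\Phi$ is transitive on $Y$. Conjugating $3$-cycles once more, we get $\Alt(X)\subset\Psi(\Gamma)$.

Let $x$ be the non-trivial image in $A'$ of a letter of $B$, or one of the eleven involutions, or $e$. By items 6--8, $\Psi(\Gamma)$ contains an element $g\pi$, where $\pi\in\Sym(X)$ and $g$ is a product of letters with disjoint supports, one of which is of the form $x_z$. Then $\Psi(\Gamma)$ contains $g\Alt(X)g^{-1}$. Take an even permutation which moves $z$ to a set $z'$ of free points and fixes the other supports. Its commutator with $g$ is $x_zx_{z'}^{-1}$. So $\Psi(\Gamma)$ contains the group generated by all $3$-cycles and all $x_zx_{z'}^{-1}$ with $z,z'$ disjoint.

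This group is normal in $\Gamma'$. For on each of its generators, conjugation by $x_z$ agrees with conjugation by $x_zx_{z'}^{-1}$ for a suitable $z'$. Hence $\Psi(\Gamma)\supset G'$. As $G'$ is perfect, $\Psi(G)=G'$.\qed

\stmt{Lemma 5.2}{For all large $j$ we can choose $A'$ with
\begin{equation}\label{size}
\log|A'|\le C\ell/\eta M
\end{equation}
so that $v^*(\Psi(K))>v$ whenever $J$ is large enough in terms of $j$ and $J_1$.}

\pf Fix $v_1<v^*(K)$ and $\delta>0$ with $v_1>(1+2\delta)v$. Put
\[
T=\lceil C_1\ell/\delta\eta M\rceil,
\]
where $C_1$ is specified below. Then $T\to\infty$ as $j\to\infty$.

The group $G\cap\Delta\cap\ker\Psi_0$ has finite index in $G\cap\Delta$, and it lies in $\prod B_i$. So for large $j$ it contains a set $\mathcal D$ of at least $e^{v_1T}$ elements of $K$-length at most $T$. We may assume that all elements of $\mathcal D$ have the same set of non-trivial coordinates. These coordinates have length at most $CT$ in $B$.

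The virtually free group $B$ embeds in a general linear group over $\Z$. Reduction modulo an integer of size $e^{CT}$, with a larger $C$, gives a finite quotient $A'$ which is injective on the elements of that length and satisfies \eqref{size}. For $g=(g_i)\in\mathcal D$, the element $\Psi(g)$ moves no point. It writes $\bar g_i$ on each point of $\Omega_i\times\{o_B\}$, and nothing elsewhere.

Let $\Omega^+$ be the set of pairs $(\omega,\sigma)$ with $\omega$ in the image of $W$ and $\theta_\sigma(\omega)=1$. Then $|\Omega^+|\ge M/(2\,m!)$. By \eqref{theta} this set is preserved by $p$, by $W_0$, and by the letters of $D_1$ other than $t_1$. On points with $(\omega,\sigma)\in\Omega^+$, the element $\Psi(p)$ adds $1$ to $k$. For $y\in Y$ put
\[
X(y)=\Omega^+\times[0,H)\times\{1\}\times\{y\}.
\]
The elements
\[
\hat a=\alpha_1\alpha_2,\qquad\hat b=p^{2H}\beta_1\beta_2p^{-2H},\qquad
\hat c=p^{2H}\gamma_1\gamma_2p^{-2H},\qquad\hat d=\hat b\hat c
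\]
lie in $G$ and have $K$-length at most $C\ell H$. Their images are permutations which carry $X(y)$ onto $X(ya),X(yb),X(yc),X(yd)$ respectively. The image of $\hat r=r_1'r_2'\in G$ preserves every $X(y)$. It writes $s$ on the points of $X(y_1)$ and nothing on the other sets $X(y)$.

Take $f$, of length $n_f$, and $Y^*$ from Lemma 4.2(ii). Let $J$ be so large that $Y^*$ injects into $Y$. Mark the points of the sets $X(y)$, $y\in Y^*$, and divide each of these sets into ordered $m$-tuples. We follow the marked points as they move.

If a marked $m$-tuple is currently in $X_0$, take $\pi\in\Alt(X_0)$ which exchanges its $i$-th point with a point of $\Omega_i\times\{o_B\}$, for each $i$, and otherwise moves only free points. For $g\in\mathcal D$, the element $\pi\Psi(g)\pi^{-1}$ writes $\bar g_i$ on the $i$-th point of the tuple. It writes nothing on other marked points, and it moves no point. By Lemma 5.1 its length is at most $T+2C_0$.

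Let $\hat f$ be $f$ with hats on its letters. A {\em round} consists of two passes.
\begin{itemize}
\item[(a)] Apply $\hat f$ letter by letter. When a marked set first reaches $X(y_0)$, write a freely chosen element of $\mathcal D$ on each of its tuples. Then apply $\hat f^{-1}$.
\item[(b)] Apply $\hat f$ again, inserting $\hat r$ when a marked set first reaches $X(y_1)$. Then apply $\hat f^{-1}$.
\end{itemize}
A round returns each marked set to its place. The number of choices made in a round is
\[
|Y^*||\Omega^+|H/m\ge\eta n_fMH/C .
\]
The letters of $\hat f^{\pm1}$ and the elements $\hat r$ have total length at most $C\ell Hn_f+C|Y^*|$. Per choice this is at most $C_1\ell/\eta M+C$, which defines $C_1$. So for large $j$ the total length per choice is at most
\[
T+2C_0+\delta T+C\le(1+2\delta)T.
\]

Any number of rounds gives an element of $G'$ in the subgroup $\Delta$ of $\Gamma'$. On the $i$-th point of a marked tuple it writes
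\[
\bar g^{(1)}_i\,s\,\bar g^{(2)}_i\,s\cdots\in A'*\langle s\rangle,
\]
where $g^{(1)},g^{(2)},\dots$ are the choices for that tuple. If $i$ is one of the non-trivial coordinates, this word is reduced. So all the choices can be recovered, and $v^*(\Psi(K))\ge v_1/(1+2\delta)>v$.\qed

\stmt{Lemma 5.3}{Let $\kappa$ be small enough in terms of $A,Z,K,L,v$. For all large $j$ and every $A'$ satisfying \eqref{size} there is $n$ such that $G'$ contains no $L$-tree of depth $n$, provided $J_1$ and $J-J_1$ are large enough.}

\pf We first describe $\Psi(g)$ for a word $g$ of length at most $n_1$ in the generators of $\Gamma$, assuming that $J_1$ and $J-J_1$ exceed $2n_1$.

Let $\Psi_1$ be the action on $X$ obtained by keeping only items 1 and 2 in the definition of $\tau$. Under $\Psi_1$, a point with initial coordinates $\zeta=(\omega,\sigma,k,\iota)$ has its $Y$-coordinate acted on by a word $f_\zeta$ in $a,b,c$, of length at most $n_1$. Put
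\[
\begin{aligned}
I_0&=(\Omega\times O_0)\cup\{(\zeta,\mathbf y,z)\mid |z|\le\rho_{\mathbf y}(f_\zeta)\},\\
I_1&=\{(\zeta,\mathbf y,z)\mid |z-J_1|\le\rho_{\mathbf y}(f_\zeta)\}.
\end{aligned}
\]
These sets are disjoint, and
\begin{equation}\label{I}
|I_1|\le|I_0|\le|\Omega||O_0|+2\sum_\zeta\rho(f_\zeta).
\end{equation}
A point starting outside $I_0$ never meets $X_0$, so it has the same trajectory under $\Psi$ as under $\Psi_1$. A point starting in $I_0$ never reaches $y_1$. Hence elements of $A'$ are written only on $I_0$, and the letters of items 7 and 8 only on $I_1$. Two points of $I_1$ which differ only in their layer travel together. So any two letters written on $I_1$ are equal involutions or have disjoint supports. It follows that $\Psi(g)$ is determined by
\begin{itemize}
\item[(a)] $\Psi_1(g)$ and the numbers $\rho_{\mathbf y}(f_\zeta)$;
\item[(b)] a permutation of $I_0$ and a subset of $I_1$;
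\item[(c)] a function $I_0\to A'$.
\end{itemize}
Let $C'$ denote constants independent of $j,A',J_1,J$ and $n_1$. Since $\Psi_1$ commutes with even translations of $z$, there are at most $(C'2^jn_1)^{C'2^j}$ possibilities for (a).

Let $\bar\Psi$ be $\Psi$ followed by the map which kills all the groups $A'_\xi$. Then $\bar\Psi(g)$ is determined by (a) and (b). For $n_1=16^j$, the second bound in Lemma 4.2(i) and \eqref{I} give $|I_0|\le C'(7/8)^jn_1$. So the ball of radius $n_1$ in $\Gamma$ has at most $\exp(C'j(7/8)^jn_1)$ images under $\bar\Psi$. Fix $j$ so large that this is at most $\exp(n_1/10L_1)$, and assume $J_1,J-J_1>2\cdot16^j$. By submultiplicativity, for every $n$,
\begin{equation}\label{bar}
\#\{\bar\Psi(g)\mid |g|\le L_1n\}\le\exp(n/10+16^j).
\end{equation}

Now let $n$ be a multiple of $R$, and assume also $J_1,J-J_1>2L_1n$. Suppose that $G'$ contains an $L$-tree of depth $n$. Translating it and lifting it edge by edge, we get an $L_1$-tree $\phi$ in $\Gamma$ with $\phi(\emptyset)=1$ and $\Psi\circ\phi$ injective. For each leaf $x$, the edges leading to $x$ spell a word for $\phi(x)$. This word consists of $n/R$ blocks, each of length at most $L_1R$. We apply the description above to it, with $n_1=L_1n$.

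If $\omega=Ng_0$, a prefix $g$ changes the coordinate $k$ under $\Psi_1$ by $\chi_\sigma(g_0g)-\chi_\sigma(g_0)$. Let $S_{\omega,\sigma}(x)$ be the sum, over the blocks, of the absolute changes of this integer. Lemma 4.1, applied to the translates by $g_0$ of the subtrees of depth $R$, gives
\[
\E_x\sum_{\omega,\sigma}S_{\omega,\sigma}(x)\le M\kappa n/\ell .
\]
So at least $2^{n-1}$ leaves satisfy $\sum S_{\omega,\sigma}(x)\le2M\kappa n/\ell$.

Fix such a leaf. Between a letter $a$ of $f_\zeta$ and an adjacent letter $b$ or $c$, the coordinate $k$ must cross a gap of width $H$. The complete blocks during this crossing contribute at least $H-2L_1R\ge H/2$ to $S_{\omega,\sigma}(x)$. Therefore $f_\zeta$ is a concatenation of at most $1+2S_{\omega,\sigma}(x)/H$ subwords, each lying in one free factor of $\Phi$. Replacing each subword by a single letter, or by the empty word, lowers each $\rho_{\mathbf y}$ by at most $1$. The first bound in Lemma 4.2(i) now gives
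\[
\rho(f_\zeta)\le4\eta S_{\omega,\sigma}(x)/H+O(1).
\]
Here and below $O(\cdot)$ is uniform in $n,J_1,J$ and $\phi$. There are $52H$ values of $(k,\iota)$, so \eqref{I} and \eqref{size} yield
\[
|I_0|\le832\,\eta M\kappa n/\ell+O(1),\qquad |I_0|\log|A'|\le C\kappa n+O(1).
\]
The constant $C$ does not depend on $\kappa$, and we require $C\kappa\le1/10$.

The element $\Psi(\phi(x))$ is determined by $\bar\Psi(\phi(x))$, the numbers $\rho_{\mathbf y}(f_\zeta)$, and the function (c). By \eqref{bar}, the leaves under consideration therefore have at most $\exp(n/5+O(\log n))$ images. For large $n$ this is less than $2^{n-1}$, which contradicts the injectivity of $\Psi\circ\phi$.\qed

\bigskip\noindent{\bf {\em Proof of Proposition 3.1.}} Choose $\kappa$ as in Lemma 5.3, and $j$ large enough for Lemmas 5.2 and 5.3. Take $A'$ from Lemma 5.2 and $n$ from Lemma 5.3. Finally choose $J_1$, and then $J$, sufficiently large. Lemmas 5.1, 5.2 and 5.3 give the three assertions of the proposition.\qed

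\begin{thebibliography}{99}

\bibitem{Ba} L.~Bartholdi, {\em The growth of Grigorchuk's torsion group}, Internat. Math. Res. Notices (1998), no.~20, 1049--1054.

\bibitem{BE12} L.~Bartholdi and A.~Erschler, {\em Growth of permutational extensions}, Invent. Math. {\bf 189} (2012), 431--455.

\bibitem{BE17} L.~Bartholdi and A.~Erschler, {\em Poisson--Furstenberg boundary and growth of groups}, arXiv:1107.5499.

\bibitem{F} H.~Furstenberg, {\em Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory {\bf 1} (1967), 1--49.

\bibitem{Gr} E.~R. Green, {\em Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem{G} R.~I. Grigorchuk, {\em Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 48} (1984), 939--985.

\bibitem{Hag} F.~Haglund, {\em Finite index subgroups of graph products}, Geom. Dedicata {\bf 135} (2008), 167--209.

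\bibitem{dlH} P.~de la Harpe, {\em On the prehistory of growth of groups}, Groups Geom. Dyn. {\bf 19} (2025), 711--730.

\bibitem{KMR} J.~Kellerhals, N.~Monod and M.~R\o rdam, {\em Non-supramenable groups acting on locally compact spaces}, Doc. Math. {\bf 18} (2013), 1597--1626.

\bibitem{L} R.~Lyons, {\em Random walks and the growth of groups}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 320} (1995), 1361--1366.

\bibitem{M} N.~Monod, {\em Fixed points in convex cones}, arXiv:1701.05537.

\bibitem{O04} R.~Okayasu, {\em Entropy of subshifts and the Macaev norm}, J. Math. Soc. Japan {\bf 56} (2004), 177--191.

\bibitem{O06} R.~Okayasu, {\em Gromov hyperbolic groups and the Macaev norm}, Pacific J. Math. {\bf 223} (2006), 141--157.

\bibitem{R} J.~M. Rosenblatt, {\em Invariant measures and growth conditions}, Trans. Amer. Math. Soc. {\bf 193} (1974), 33--53.

\bibitem{SS} R.~Sauer and E.~Schesler, {\em Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

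\bibitem{V93} D.~Voiculescu, {\em Entropy of random walks on groups and the Macaev norm}, Proc. Amer. Math. Soc. {\bf 119} (1993), 971--977.

\bibitem{V16} D.-V. Voiculescu, {\em A remark about supramenability and the Macaev norm}, arXiv:1605.02135.

\bibitem{V18} D.-V. Voiculescu, {\em Commutants mod normed ideals}, arXiv:1810.12497.

\end{thebibliography}

\end{document}
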